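\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\Gm{\mathbb{G}_m}
\def\Ga{\mathbb{G}_a}
\def\O{\mathcal{O}}
\def\Gr{\mathrm{Gr}}
\def\IC{\mathrm{IC}}
\def\Gl{{G^\vee}}
\def\Ml{{M^\vee}}
\def\g{\mathfrak{g}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cC{\mathcal{C}}
\def\sK{\mathsf{K}}
\def\pt{\mathrm{pt}}
\def\PGL{\mathrm{PGL}}
\def\PSO{\mathrm{PSO}}
\def\PSp{\mathrm{PSp}}
\def\Spin{\mathrm{Spin}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\CT}{CT}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
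\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Shalika and Ginzburg--Rallis Models\\ and Relative Langlands Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Shalika model and the Ginzburg--Rallis model are basic examples of spherical varieties twisted by a degenerate Whittaker character. We describe their unramified categories of sheaves by coherent sheaves on the dual side, and do the same for eight related models, among them one for $E_6$ and one for $E_7$. This gives the equivalence predicted for these models by the local conjecture of Ben-Zvi, Sakellaridis and Venkatesh.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Whittaker inductions}

The Shalika period on $\mathrm{GL}_{2n}$ detects representations of symplectic type. The Ginzburg--Rallis period on $\mathrm{GL}_6$ is related to the central value of the exterior cube $L$-function. Both are integrals over a non-reductive subgroup against a character, and both come from the following construction.

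Let $G$ be an adjoint group and $(e,h,f)$ an even $\mathfrak{sl}_2$-triple in $\g$. The cocharacter $x=h/2$ defines a parabolic subgroup $P=LU$, and $f$ defines a character $\chi\colon U\to\Ga$. Let $H$ be a connected reductive subgroup centralizing the triple, and put $J=H\ltimes U$. The variety $X=J\backslash G$, twisted by $\chi$, is the Whittaker induction of $H\backslash L$.

We consider the category $\cC$ of $(J_F,\chi)$-equivariant sheaves on the affine Grassmannian $\Gr_G$. It has a basic object $\delta$ and a Hecke action $\star$ of $\Rep(\Gl)$. Its deequivariantized Ext algebra is
\[
A=\bigoplus_{W\in\mathrm{Irr}\,\Gl}\Ext^*(\delta,W\star\delta)\otimes W^*.
\]
Adding equivariance for loop rotation gives an algebra $A_\hbar$.

In the cases of Table \ref{table}, the adjoint group of $L$ is $H^s$, with $H$ embedded diagonally. The first row is the Shalika model, and the fifth is the Ginzburg--Rallis model. The rows with $s=3$ are, up to center, all the split non-reductive models in the list of Wan and Zhang \cite{WZ}. The last column is explained in Section \ref{examples}.

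\begin{table}[ht]
\centering\small
\begin{tabular}{c|llllll}
$s$&$G$&$f$&$H$&$V$&$\Ml$&$C$\\\hline
2&$\PGL_{2n}$, $n\ge2$&$(2^n)$&$\PGL_n$&$\wedge^2$&$T^*(\mathrm{SL}_{2n}/\mathrm{Sp}_{2n})$&$nA_1$\\
2&$\PSO_{2n}$, $n\ge4$&$(2n-3,1^3)$&$\PGL_2$&std&$T^*(\Spin_{2n}/\Spin_{2n-1})$&$D_{n-1}$\\
2&$\PSp_6$&$(3,3)$&$\PGL_2$&spin&$T^*(\Spin_7/G_2)$&$A_2$\\
2&$E_6$&$D_4$&$\PGL_3$&$\mathbf{27}$&$T^*(E_6/F_4)$&$D_4$\\\hline
3&$\PGL_6$&$(3,3)$&$\PGL_2$&$\wedge^3$&$V$&$2A_2$\\
3&$\PSp_{10}$&$(5,5)$&$\PGL_2$&spin&$V$&$A_4$\\
3&$\PSO_{12}$&$(6,6)$&$\PGL_2$&half-spin&$V$&$A_5$\\
3&$E_7$&$E_6$&$\PGL_2$&$\mathbf{56}$&$V$&$E_6$\\
3&$\PSp_6\times\PGL_2$&$((3,3),0)$&$\PGL_2$&spin$\,\otimes\,$std&$V$&$A_2$\\
3&$\PSO_8\times\PGL_2$&$((4,4),0)$&$\PGL_2$&half-spin$\,\otimes\,$std&$V$&$A_3$
\end{tabular}
\caption{The models. Here $V$ is a representation of $\Gl$.}\label{table}
\end{table}

For $s=2$, write $\Ml=T^*(\Gl/G_X^\vee)$ and put the fibrewise linear functions in degree $2$. For $s=3$, put the linear functions on the symplectic representation $\Ml=V$ in degree $1$. Regard $\Lambda[\Ml]$ as a dg algebra with zero differential, where $\Lambda=\overline{\mathbb Q}_\ell$.

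\begin{thm}\label{main}
For every row of Table \ref{table} there is a $\Rep(\Gl)$-linear equivalence
\[
\cC\simeq\Perf^{\Gl}(\Lambda[\Ml])
\]
which takes $\delta$ to the structure sheaf. The map $\Sym(\g^\vee[-2])\to A$ given by the derived Satake category becomes the pullback along the moment map. The algebra $A_\hbar$ is the Rees algebra of differential operators on $\Gl/G_X^\vee$ when $s=2$, and of the Weyl algebra of $V$ when $s=3$.
\end{thm}

Part of the argument applies to every even Whittaker induction. Let $S$ be a maximal torus of $H$, let $C=Z_G(S)$, and set
\[
D=\dim G-\dim C+2\dim S.
\]

\begin{thm}\label{general}
For any even triple and any $H$ as above, $A_\hbar$ is pure and is free over $H^*_{H\times\Gm}(\pt)$. The dg algebra underlying $A$ is formal. If $f$ is regular in the Lie algebra of $C$, then $A$ is a commutative domain of transcendence degree at most $D$.
\end{thm}

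\begin{remark}
We use $\ell$-adic sheaves in large characteristic. We do not prove the conjecture for Whittaker inductions outside the table. The compatibility with Hecke operators is the one stated in Theorem \ref{main}. We make no claim about factorization, or about the higher coherences of the derived Satake action.
\end{remark}

\subsection{Relative Langlands duality}

In \cite[Conjecture 7.5.1]{BZSV}, Ben-Zvi, Sakellaridis and Venkatesh predict that sheaves on $X_F/G_\O$ are described by a dual Hamiltonian space $\Ml$. Their Plancherel algebra conjecture \cite[Conjecture 8.1.8]{BZSV} says that $A=\Lambda[\Ml]$. Both statements include varieties twisted by a character.

Without a twist, the group case is the derived Satake equivalence \cite{BF}. The Gross--Prasad cases of corank one are treated in \cite{BFGT,BFT1}, the dual pair of general linear groups in \cite{Fu}, and linear periods in the recent paper \cite{CDMN}. With a twist, the cases that we know of in the literature are the Whittaker model \cite{FGV} and the Bessel-type models of general linear groups \cite{TY}. For the Shalika model and the rows with $s=3$, the unramified calculations of \cite{Sak,WZ} give the expected answer at the level of functions. The duals in the case $s=3$ are discussed in \cite{MWZ}.

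The row $\PSp_6\times\PGL_2$ has another origin. There $\Gl=\Spin_7\times\mathrm{SL}_2$ and $V$ are the even and odd parts of the supergroup $F(4)$. Theorem \ref{main} is then the untwisted derived form of the Gaiotto conjecture for $F(4)$, see \cite[\S3]{BFT2}. The form with a generic quantum parameter is the subject of \cite{FTY}. The last row is an orthogonal Bessel model by triality, and we keep it for completeness.

\subsection{Connection with Coulomb branches}

The scheme $\Spec A$ is a twisted version of the S-dual defined in \cite{Nak} through Coulomb branches. We compute it by the plan of Fu \cite{Fu}. The generators are Ext classes for one small representation. The algebra is free over the equivariant cohomology of a point, so it can be studied by localization to torus fixed points. This kind of localization goes back to \cite{BF,BFN}.

Two further steps are needed here. First, freeness is not evident in the presence of $\chi$. We reduce the integral over $U_F$ to a bounded subgroup, where a contraction proves purity. The subgroups are modelled on those of Raskin \cite{Ras}, and the bounded model on \cite{BGMRR}. Both papers concern a regular nilpotent.

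Second, \cite{Fu} ends by comparing fibres over generic points of hyperplanes. When $H$ has rank one, the only hyperplane is the origin, and this reduces nothing. We use the Poisson bracket instead to split off the generators as a tensor factor. Localization then shows that nothing is left. This imitates the decoupling of free hypermultiplets in the ``ugly'' theories of Gaiotto and Witten \cite{GW}.

\section{Definition of the categories}

\subsection{Notations}

Let $k=\overline{\mathbb F}_p$, with $p\ne\ell$ large compared with the root system of $G$. In particular the Killing form $\kappa$ is nondegenerate, and the theory of $\mathfrak{sl}_2$-triples works as in characteristic zero. Put $F=k((t))$ and $\O=k[[t]]$. All data are defined and split over a finite field. A graded vector space is \emph{pure} if Frobenius acts on its degree $i$ part with weight $i$.

Choose a maximal torus $T\subset L$ containing $S$, and a Borel subgroup $B=TN\subset P$. We write $\rho$ for the half sum of the positive roots, and $(\ ,\ )$ for the positive definite Killing form on $X_*(T)\otimes\mathbb R$. Let $\g=\bigoplus\g_j$ be the grading by $x$, so that $f\in\g_{-1}$. We use four standard facts:
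\begin{itemize}
\item simple roots have degree $0$ or $1$;
\item $(\ad f)^{2j}\colon\g_j\to\g_{-j}$ is an isomorphism;
\item the orbit map $L\to\g_{-1}$ of $f$ is smooth, with dense image;
\item the map $u\mapsto\Ad(u)f$ is a closed embedding of $U$, see \cite[Lemma 2.1]{GG}.
\end{itemize}

Let $\IC_W$ be the perverse sheaf of weight zero attached to $W\in\Rep(\Gl)$. From \cite{MV} we use that the closure of $N_Ft^\mu$ is $\bigcup_{\mu'\le\mu}N_Ft^{\mu'}$. This orbit meets $\overline{\Gr}{}^\lambda$ only if $\mu$ is a weight of the irreducible representation $V_\lambda$. Moreover
\begin{equation}\label{mv}
\dim(N_Ft^\mu\cap\Gr^\lambda)\le\pair\rho{\lambda+\mu},\qquad N_Ft^\lambda\cap\overline{\Gr}{}^\lambda=N_\O t^\lambda .
\end{equation}

\subsection{The twisted model}

Define $\chi\colon J_F\to\Ga$ to be trivial on $H_F$ and equal to $\res\kappa(f,\log u)$ on $u\in U_F$. Let $\cL$ be the pullback of the Artin--Schreier sheaf under $\chi$. We work in the stable $\infty$-category of $(J_F,\cL)$-equivariant ind-constructible sheaves on $\Gr=\Gr_G$, defined using $!$-pullbacks.

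A point is \emph{relevant} if $\chi$ vanishes on its stabilizer. A locus without relevant points carries no nonzero equivariant sheaf. A relevant orbit $j\colon O\to\Gr$ gives an object $\nabla_O=j_*(\omega_O\otimes\cL)$. Let $\cC$ be the idempotent complete stable subcategory generated by these objects. The basic object $\delta$ is $\nabla_O$ for the orbit $O=\Gr_J$ of the base point.

Every $U_F$-orbit contains a unique point $z\in\Gr_L$. Let $\lambda(z)$ be the $L$-dominant coweight with $z\in L_\O t^{\lambda(z)}$. The stabilizer of $z$ in $J_F$ is the semidirect product of its stabilizers in $H_F$ and $U_F$. If $z$ is represented by $l\in L_F$, then
\begin{equation}\label{relevant}
z\text{ is relevant}\iff\Ad(l^{-1})f\in\g_\O .
\end{equation}

\begin{lem}\label{ineq}
Let $f'\in\Ad(L_\O)f$, $\lambda\in X_*(T)$ and $c\in\mathbb Z$. If $\Ad(t^{-\lambda})f'\in t^c\g_\O$, then $(x,\lambda)\ge c\,(x,x)$.
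\end{lem}

\begin{proof}
Put $f''=\Ad(t^{-\lambda})f'$ and let $j>0$. The determinant of $(\ad f'')^{2j}\colon\g_{j,F}\to\g_{-j,F}$ has valuation $\tr(\lambda|\g_j)-\tr(\lambda|\g_{-j})$, where the traces mean sums of weights. By assumption this is at least $2jc\dim\g_j$. Multiply by $j$ and sum over $j$.
\end{proof}

\begin{lem}\label{clean}
The boundary of $\Gr_J$ in $\Gr$ has no relevant point.
\end{lem}

\begin{proof}
The function $(x,\lambda(z))$ is locally constant on $\Gr_L$. It vanishes on $\Gr_H$, since $\g_j\cong\g_{-j}$ as $H$-modules. Since $\Gr_H$ is closed in $\Gr_L$, the closure relations for semi-infinite orbits show that it is negative on the boundary of $\Gr_J$. By \eqref{relevant} and Lemma \ref{ineq}, it is nonnegative at relevant points.
\end{proof}

Hence $\delta$ is also a $!$-extension, and $\Ext^*(\delta,\cF)$ is the $J_\O$-equivariant cohomology of the costalk of $\cF$ at the base point.

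\subsection{Hecke action}

Set $W\star\cF=\cF*\IC_{W^*}$. Base change gives
\begin{equation}\label{ext}
A(W):=\Ext^*(\delta,W\star\delta)=H^*_{J_\O}(\Gr_J,\,i^!\IC_W\otimes\cL),
\end{equation}
where $i$ denotes the embedding into $\Gr$. Composition makes $A=\bigoplus A(W)\otimes W^*$ a graded algebra with a $\Gl$-action, and $A^{\Gl}=H^*_H(\pt)$.

Let $\sigma$ be the action of $\Gm$ by loop rotation combined with $\Ad x$. It has weight $n+j$ on $\g_jt^n$, so it preserves $\chi$. Adding equivariance for $\sigma$ defines $A_\hbar(W)$ and $A_\hbar$, where $\hbar$ is central of degree $2$.

By \cite[\S2]{BF}, the Ext groups between the sheaves $\IC_W$, equivariant for loop rotation, are the Hom spaces between free Harish-Chandra bimodules over $U_\hbar(\g^\vee)$, compatibly with convolution. Acting on $\delta$, we obtain a homomorphism $\mu\colon U_\hbar(\g^\vee)\to A_\hbar$. It puts $\g^\vee$ in degree $2$ and satisfies
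\begin{equation}\label{moment}
[\mu(y),a]=\hbar\,(y\cdot a),\qquad y\in\g^\vee,\ a\in A_\hbar .
\end{equation}

\section{Standard objects}

In this section $(G,f,H)$ is a row of Table \ref{table}.

\subsection{Relevant orbits}

Let $B_L^-$ be the Borel subgroup of $L$ opposite to $B\cap L$. Choose $\gamma\in L(k)$ such that the $s$ Borel subgroups of $H$ defined by $\gamma B_L^-\gamma^{-1}$ are pairwise opposite. This is possible because $H=\PGL_2$ when $s=3$. The set $H\gamma B_L^-$ is open in $L$. For an $L$-dominant coweight $\theta$, put $z_\theta=\gamma t^\theta\in\Gr_L$ and $O_\theta=J_Fz_\theta$.

\begin{lem}\label{cartan}
\begin{enumerate}
\item[(a)] The $J_F$-orbits in $\Gr$ are the $O_\theta$. They are locally closed and have connected stabilizers.
\item[(b)] If $z\in H_Fz_\theta$, then $\pair\rho{\lambda(z)}\ge\pair\rho\theta$. If equality holds, then $z\in H_\O z_{\lambda(z)}$.
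\item[(c)] If $g\in H_F$ and $\lambda(gz_\theta)=\theta$, then $g\in H_\O$.
\end{enumerate}
\end{lem}

\begin{proof}
A point $z\in\Gr_L$ is determined by its component and its image $(z_1,\dots,z_s)$ in $\Gr_H^s$. Let $o$ be the base point of $\Gr_H$, and $\lambda_i$ the position of $z_i$ relative to $o$. The relative position of $z_i$ and $z_j$ is at most $\lambda_i^*+\lambda_j$, where $*$ is the opposition involution. Say that $o$ is \emph{central} if equality holds for all $i\ne j$.

We can make $o$ central by applying an element of $H_F$. For $s=2$, move $z_1$ to $o$. For $s=3$, the $z_i$ are vertices of a tree, and we move the center of their tripod to $o$.

The point $o$ is central exactly when $z\in H_\O z_{\lambda(z)}$. For $s=2$ this says that the three points lie in one apartment, with $z_1$ and $z_2$ in opposite chambers. For $s=3$ it follows from the transitivity of $\PGL_2(\O)$ on triples in $\mathbb P^1(\O)$ that are distinct modulo $t$.

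The rational character $\rho-\rho_L$ of $L$ is trivial on $H$. So, up to a constant on each orbit, $\pair\rho{\lambda(z)}$ equals $\sum_i\pair{\rho_H}{\lambda_i}$. Summing the inequalities above over $i<j$ shows that this is minimal exactly when $o$ is central. This proves (b). A central point is determined by $z_1$, $z_2$ and $\lambda_1$, which proves (c).

Inside a component of $\Gr_L$, an $H_F$-orbit is cut out by the relative positions of the $z_i$, so it is locally closed. For $s=2$, its stabilizer is conjugate to a group $H_\O\cap t^\eta H_\O t^{-\eta}$. For $s=3$, it is the subgroup of $\PGL_2(\O)$ fixing the points $0,1,\infty$ modulo three given powers of $t$. These groups are connected, and the stabilizer in $U_F$ is pro-unipotent and connected.
\end{proof}

\begin{prop}\label{orbits}
The orbit $O_\theta$ is relevant if and only if $\theta$ is dominant for $G$.
\end{prop}

\begin{proof}
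If $\theta$ is dominant, apply \eqref{relevant}. For the converse, let $\alpha$ be a simple root of degree $1$, with root vector $e_\alpha$. The function $l\mapsto\kappa(f,\Ad(l)e_\alpha)$ on $L$ is left $H$-invariant and is a right eigenfunction for $B_L^-$. It is nonzero because $\Ad(L)f$ is dense in $\g_{-1}$. Hence it does not vanish at $\gamma$. So $\Ad(\gamma^{-1})f$ has a nonzero component along $-\alpha$, and \eqref{relevant} forces $\pair\alpha\theta\ge0$.
\end{proof}

\subsection{Generation}

By Lemma \ref{cartan}(b), the number $\pair\rho\theta$ depends only on $O_\theta$. Call it the \emph{height}. By Proposition \ref{orbits}, only finitely many relevant orbits have height below a given bound.

\begin{prop}\label{generation}
The objects $W\star\delta$ lie in $\cC$ and generate it.
\end{prop}

\begin{proof}
Let $\theta$ be dominant and $\cF=\delta*\IC_{V_\theta}$. The costalk of $\cF$ at $z_{\theta'}$ is the cohomology of a constructible complex on the variety
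\[
Z=\{y\in\Gr_J: y^{-1}z_{\theta'}\in\overline{\Gr}{}^\theta\}.
\]
For $y\in Z$, write $y^{-1}=ug$ with $u\in U_F$ and $g\in H_F$. The orbit $U_Fgz_{\theta'}$ meets $\overline{\Gr}{}^\theta$, so $\lambda(gz_{\theta'})$ is a weight of $V_\theta$. Therefore
\[
\pair\rho{\theta'}\le\pair\rho{\lambda(gz_{\theta'})}\le\pair\rho\theta .
\]
If both are equalities, then $\lambda(gz_{\theta'})=\theta$, and $O_{\theta'}=O_\theta$ by Lemma \ref{cartan}(b).

Now take $\theta'=\theta$. Then $g\in H_\O$ by Lemma \ref{cartan}(c). The stabilizer of $t^\theta$ in $U_F$ lies in $U_\O$, so \eqref{mv} gives $u\in U_\O$. Thus $Z$ is a point, and the costalk has dimension one.

The stabilizers are connected. So $\cF$ is a finite iterated extension of one shift of $\nabla_{O_\theta}$ and of shifts of objects $\nabla_O$ of smaller height. Induction on the height finishes the proof.
\end{proof}

\section{Deequivariantization}

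Until Section \ref{degrees}, the even triple and $H$ are arbitrary. For $\nu\in X_*(S)$, the element $t^\nu$ fixes $f$. So $\cL$ descends to the orbit $U_Ft^\nu$, which is a fibre of $\Gr_J\to\Gr_H$. Put
\[
E_\nu(W)=H^*(U_Ft^\nu,\,i^!\IC_W\otimes\cL).
\]
Its dual is $H^*_c(U_Ft^\nu,\IC_W\otimes\cL^{-1})$.

\subsection{Passing to a bounded subgroup}

For real numbers $r\ge1$ and $d\ge0$, let $G_{r,d}\subset G_F$ be the Moy--Prasad subgroup whose Lie algebra is spanned by the $\g_jt^n$ with $n+rj\ge d$. We call $n+rj$ the depth. Define $G_{r,d+}$ by the strict inequality. Put
\[
U_r=U_F\cap G_{r,0},\qquad U_r^+=U_F\cap G_{r,0+}.
\]
The groups $U_r$ increase with $r$, jump at a discrete set, and exhaust $U_F$. For $r>1$ we have $U_r^+=U_{r-\varepsilon}$ when $\varepsilon>0$ is small.

\begin{lem}\label{bounded}
$H^*_c(U_Ft^\nu,\IC_W\otimes\cL^{-1})=H^*_c(U_1t^\nu,\IC_W\otimes\cL^{-1})$.
\end{lem}

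\begin{proof}
The support of $\IC_W$ meets $U_Ft^\nu$ inside some $U_rt^\nu$. So it suffices to show, for each $r>1$, that the cohomology of $U_rt^\nu\setminus U_r^+t^\nu$ vanishes.

Write $U_r=U_r^+\rtimes\bar U$, where the Lie algebra of $\bar U$ has depth exactly zero. The character $\chi$ is trivial on $\bar U$, because $\g_1t^{-1}$ has depth $r-1>0$. Let $\bar U_\nu$ be the stabilizer of $t^\nu$ in $\bar U$. Then $U_rt^\nu$ fibres over $\bar U/\bar U_\nu$, with fibres $U_r^+z$ for $z=\bar ut^\nu$. We show that such a fibre has zero cohomology unless $\bar u\in\bar U_\nu$.

Consider the group $\sK=U_r^+G_{r,r-1}$. The functional $\res\kappa(f,\cdot)$ defines a character of the vector group $G_{r,r-1}/G_{r,(r-1)+}$, on which $U_r^+$ acts trivially. Hence $\chi$ extends from $U_r^+$ to a character of $\sK$. We have the Iwahori factorization $\sK=\sK^-U_r^+$, where $\sK^-$ is the part of $G_{r,r-1}$ in degrees $j\le0$. The group $\sK^-$ lies in $G_\O$, and $\chi$ is trivial on it.

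Since $\IC_W$ is $G_\O$-equivariant, the cohomology of $U_r^+z$ agrees up to shift with that of the complex
\[
(g\mapsto gz)^*\IC_W\otimes\cL^{-1}
\]
on a finite-dimensional quotient of $\sK$. The latter vanishes if $\chi$ is nontrivial on a connected subgroup fixing $z$. One such subgroup is
\[
\bar u\,(G_{r,r-1}\cap t^\nu G_\O t^{-\nu})\,\bar u^{-1}.
\]
Suppose $\chi$ is trivial on it. Then $\Ad(\bar u^{-1})f$ is orthogonal, for $\res\kappa$, to the depth $r-1$ part of the lattice $\Ad(t^\nu)\g_\O$. The element $\Ad(\bar u^{-1})f$ is homogeneous of depth $-r$, so it is also orthogonal to the parts of every other depth. The lattice is self-dual, hence contains $\Ad(\bar u^{-1})f$.

Thus $u'=t^{-\nu}\bar u^{-1}t^\nu$ satisfies $\Ad(u')f\in\g_\O$. The orbit map of $f$ is a closed embedding of $U$, so $u'\in U_\O$. This means that $\bar u\in\bar U_\nu$.
\end{proof}

\subsection{Purity}

Now put $\sK=U_1G_{1,0+}$. The group $G_{1,0}=t^{-x}G_\O t^x$ has reductive quotient $G$, and $\sK$ is the preimage of $U$. So $\chi$ extends to $\sK$. As before $\sK=U_1\sK^-$, where $\sK^-\subset G_\O$ and $\chi$ is trivial on $\sK^-$.

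\begin{lem}\label{baby}
The boundary of the $\sK$-orbit of the base point has no point that is relevant for $(\sK,\chi)$.
\end{lem}

\begin{proof}
The group $\sK\rtimes L$ is parahoric. So every $\sK$-orbit contains a point $lt^{\lambda-x}$ with $l\in L(k)$ and $\lambda\in X_*(T)$. Suppose this point lies in the closure of the base orbit. Then $t^\lambda\in\overline{\Gr}{}^x$, so $(\lambda,\lambda)\le(x,x)$.

The stabilizer of $t^{\lambda-x}$ contains the root subgroup of $\g_\alpha t^{-1}$ for every root $\alpha$ of degree $1$ with $\pair\alpha\lambda\le0$. If the point is relevant, then $f'=\Ad(l^{-1})f$ has no component along $-\alpha$ for these roots. That is, $\Ad(t^{-\lambda})f'\in t\g_\O$. Lemma \ref{ineq} gives $(x,\lambda)\ge(x,x)$. By the Cauchy--Schwarz inequality $\lambda=x$, and the point is the base point.
\end{proof}

\begin{prop}\label{pure}
$E_\nu(W)$ is pure.
\end{prop}

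\begin{proof}
Let $\mathcal B$ be the extension by zero of $\cL$ from $\sK\cdot1=U_1\cdot1$. By Lemma \ref{baby} it is also the $*$-extension, so it is pure. Convolution is proper, so $\mathcal G=\mathcal B*\IC_W$ is pure by \cite{De}. Its stalk at $t^\nu$ is $H^*_c(U_1t^\nu,\IC_W\otimes\cL^{-1})$, up to a shift and the matching Tate twist. By Lemma \ref{bounded}, it remains to show that this stalk is pure.

Choose a Borel subgroup $B'$ of $L$ containing $T$ and fixing $t^\nu$. Then $I=\sK\rtimes B'$ is an Iwahori subgroup, and $It^\nu=\sK t^\nu$. Take an $I$-stable projective subvariety containing $t^\nu$ and the support of $\mathcal G$. As in \cite{KL}, a neighbourhood of $t^\nu$ in it is a product $\sK t^\nu\times\Sigma$. Here $\Sigma$ is cut out by the orbit of the opposite Iwahori, and the product map is the action of a subgroup of $\sK$. Since $\mathcal G$ is $(\sK,\cL)$-equivariant, its restriction to $\Sigma$ is pure.

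The directions along $\Sigma$ are affine roots $\g_\alpha t^n$ with $n<\pair\alpha\nu$ that do not lie in $I$. (We allow $\alpha=0$.) For such a root there are two possibilities:
\[
n+\pair\alpha x<0,\qquad\text{or}\qquad n+\pair\alpha x=0\ \text{ and }\ \pair\alpha\nu>n\ge0 .
\]
For $m\gg0$, the cocharacter $\sigma^m\nu^{-1}$ has negative weight on all of them, so it contracts $\Sigma$ to $t^\nu$. It preserves $\chi$, so $\mathcal G$ is equivariant for it. The stalk of $\mathcal G$ at $t^\nu$ therefore equals $H^*(\Sigma,\mathcal G)$. A stalk can only lower weights and $H^*$ can only raise them, so it is pure.
\end{proof}

\begin{cor}\label{free}
$A_\hbar(W)$ is pure and free over $H^*_{H\times\Gm}(\pt)$, and $A=A_\hbar/\hbar A_\hbar$. The space $A(W)$ has a finite filtration with graded pieces
\[
H^*_{Z_H(\nu)}(\pt)\otimes E_\nu(W)[2\dim\Gr_H^\nu],\qquad\nu\in X_*(S)\text{ dominant for }H .
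\]
The dg algebra underlying $A$ is $\Gl$-equivariantly formal.
\end{cor}

\begin{proof}
Stratify $\Gr_J$ by the preimages of the orbits $\Gr_H^\nu$. Up to the indicated shift, the contribution of a stratum to $A_\hbar(W)$ is the $Z_H(\nu)\times\Gm$-equivariant version of $E_\nu(W)$. The group $Z_H(\nu)$ is connected. By Proposition \ref{pure}, the spectral sequence for equivariant cohomology degenerates. So each contribution is pure and free, and the long exact sequences of the stratification split. The statements for $A$ follow by base change.

Frobenius acts on the dg algebra, commutes with $\Gl$, and has weight $i$ on the cohomology in degree $i$. This implies formality by the usual weight argument, see \cite[5.3]{De} and \cite[\S6]{BF}.
\end{proof}

\subsection{Degrees}\label{degrees}

\begin{prop}\label{deg}
For every row of the table, $A^i=0$ for $i<0$. If $s=3$, then $A^0=\Lambda$.
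\end{prop}

\begin{proof}
Conjugating by $L$, we may replace $\nu$ in $U_Ft^\nu$ by its $L$-antidominant conjugate. Then \eqref{mv} gives
\[
2\dim(U_Ft^\nu\cap\Gr^\lambda)\le\dim\Gr^\lambda-\dim\Gr_L^\nu .
\]
The $!$-restriction of $\IC_W$ to $\Gr^\lambda$ lies in degrees $\ge-\dim\Gr^\lambda$. For irreducible $W$ the inequality is strict off the open stratum. Hence $E_\nu(W)$ lies in degrees $\ge\dim\Gr_L^\nu=s\dim\Gr_H^\nu$. By Corollary \ref{free}, the stratum $\nu$ contributes to $A$ in degrees $\ge(s-2)\dim\Gr_H^\nu$.

Let $s=3$. Then only $\nu=0$ contributes to $A^0$. The degree zero part of $E_0(V_\lambda)$ can only come from irreducible components $Y$ of $(U_F\cdot1)\cap\Gr^\lambda$ of dimension $\pair\rho\lambda$ on which $\cL$ is constant. The function $\chi$ on $Y$ is homogeneous of weight one for $x$, so it must vanish on $Y$. We show that this forces $\lambda=0$.

The component $Y$ is stable under $L_\O$, and $\Ad(L_\O)f$ spans $\g_{-1,\O}$. So if $u\cdot1\in Y$, the degree one part of $\log u$ is integral. Let $P_i=L_iN_i$ be the minimal parabolic subgroup attached to any simple root. It follows that $Y\subset N_{i,F}\cdot1$.

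By \eqref{mv}, the intersection $(N_{i,F}\cdot1)\cap\Gr^\lambda$ has dimension at most $\dim Y$. So $\overline Y$ is the closure of one of its components, and is stable under the connected group $L_{i,\O}$. These groups generate $G_\O$. Hence $\overline Y\supset\Gr^\lambda$, which gives $2\pair\rho\lambda\le\pair\rho\lambda$ and $\lambda=0$.
\end{proof}

\section{Examples}\label{examples}

\subsection{The models in the table}

In the classical rows, $H$ acts on the multiplicity space of the repeated Jordan block of $f$. In the last two rows it also maps identically to the factor $\PGL_2$. In the exceptional rows it is the reductive centralizer of the triple, and as modules over $H\times\mathrm{SL}_2$
\begin{align*}
\mathfrak e_6&=\mathfrak h\otimes(\mathbf1\oplus\mathbf7)\oplus(\mathbf3\oplus\mathbf{11}),\\
\mathfrak e_7&=\mathfrak h\otimes(\mathbf1\oplus\mathbf9\oplus\mathbf{17})\oplus(\mathbf3\oplus\mathbf{11}\oplus\mathbf{15}\oplus\mathbf{23}).
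\end{align*}
Write $H=\PGL_m$. Let $\epsilon_1,\dots,\epsilon_m\in X_*(S)$ be the Weyl conjugates of its first fundamental coweight. The following properties are read off from these descriptions.
\begin{enumerate}
\item[(E1)] As an $H$-module, $\g$ is a sum of trivial and adjoint representations. The derived algebra of $\g_0$ is $\mathfrak h^s$. In particular $\epsilon_1$ is minuscule for $G$. The representation with this extremal weight is $V$.
\item[(E2)] The root system of $C$ is given in the last column of the table, and $f$ is regular in the Lie algebra of $C$. The values of $D$, row by row, are
\[
2(n-1)(2n+1),\quad4n-2,\quad14,\quad52,\quad20,\quad32,\quad32,\quad56,\quad16,\quad16 .
\]
In each case $D=\dim\Ml$.
\item[(E3)] No difference $\epsilon_a-\epsilon_b$ is a coroot of $G$. For a simply laced simple group it is too long, being a sum of $s$ orthogonal coroots. For $\PSp_{2n}$ it is $\pm(1,\dots,1)$ with $n\ge3$. For a product it has nonzero components in both factors.
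\item[(E4)] For $s=2$, the ring $\Lambda[V]^{\Gl}$ is generated by one polynomial $Q$. It is the Pfaffian, a quadratic form, or the Cartan cubic. Every nonzero level set of $Q$ is the homogeneous space $\Gl/G_X^\vee$, and $G_X^\vee$ is connected and semisimple.
\end{enumerate}

Let $v_a\in V$ be a nonzero vector of weight $\epsilon_a$. A sum of weight vectors has a closed orbit if no two of its weights differ by a root and $0$ lies in the relative interior of their convex hull \cite[Proposition 1.2]{DK}. By (E3) this applies to
\begin{equation}\label{vector}
v=c_1v_1+\dots+c_mv_m,\qquad c_1\cdots c_m\ne0,
\end{equation}
over any field extension of $\Lambda$. So some homogeneous invariant of positive degree is nonzero at $v$.

\subsection{The action by the minuscule representation}

Put $\nu=\epsilon_1$. The support of $\IC_V$ is the flag variety $G\cdot t^\nu$. The part of $\Gr_J\cap(G\cdot t^\nu)$ over the closed orbit $\Gr_H^\nu$ is the smooth variety $Y=J\cdot t^\nu$. The function $\chi$ vanishes on $Y$. By \eqref{ext}, the fundamental class of $Y$ defines an element $w\in A_\hbar(V)$.

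Let $a$ be the number of roots of $U$ with $\pair\alpha\nu=1$, and let $b=\dim\Gr_H^\nu$. Since $\g_j\cong\g_{-j}$ as $H$-modules, $\dim G\cdot t^\nu=2a+sb$. Also $\dim Y=a+b$. Therefore
\[
\deg w=\dim G\cdot t^\nu-2\dim Y=(s-2)b=s-2 .
\]
The last equality holds because $b=1$ when $s=3$. So $w$ gives an equivariant embedding $V^*\subset A^{s-2}$.

The $S$-fixed points of $Y$ are the $t^{\epsilon_a}$. After localization we have
\begin{equation}\label{wloc}
w=\sum_{a=1}^m\frac{[t^{\epsilon_a}]}{e_a},
\end{equation}
where $e_a$ is the $S\times\Gm$-equivariant Euler class of the tangent space. It remains nonzero at $\hbar=0$.

\section{Localization}

\subsection{Passing to the fixed points}

Suppose only that $f$ is regular in the Lie algebra of $C$. Let $\mathcal K$ be the fraction field of $H_S^*(\pt)$. Elements of $X_*(S)$ are characters of the Levi subgroup $C^\vee\subset\Gl$. Let $C_0^\vee$ be their common kernel.

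\begin{prop}\label{loc}
There is an injective $\Gl$-equivariant algebra homomorphism
\[
\iota\colon A\longrightarrow\Lambda[\Gl/C_0^\vee]\otimes\mathcal K .
\]
In the cases of the table, evaluating $\iota|_{V^*}$ at the base point gives a vector of the form \eqref{vector}, with $c_a\in\mathcal K^\times$.
\end{prop}

\begin{proof}
Put $J_S=S\times(U\cap C)$. Then $U\cap C$ is a maximal unipotent subgroup of $C$, on which $\chi$ is nondegenerate. The $S$-fixed locus of $\Gr_J$ is $\Gr_{J_S}$. Let $\delta_S$ and $A_S$ be the basic object and the Ext algebra for $J_S$ acting on $\Gr_G$. Lemma \ref{clean}, applied in $C$, shows that \eqref{ext} holds for $J_S$ too.

\emph{From $J$ to $J_S$.} Forgetting equivariance commutes with the Hecke action. The closed embedding $\Gr_{J_S}\subset\Gr_J$ gives a morphism $\epsilon\colon\delta_S\to\delta$ of $J_S$-equivariant objects. Consider
\[
\mathsf M=\bigoplus_W\Ext^*(\delta_S,W\star\delta)\otimes W^*=\bigoplus_WH_S^*(\Gr_J,\,i^!\IC_W\otimes\cL)\otimes W^* .
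\]
Composition makes it a bimodule over $A$ and $A_S$. The map $a\mapsto a\circ\epsilon$ restricts equivariance from $H$ to $S$, so it is injective. The map $a'\mapsto\epsilon\circ a'$ is the pushforward from the fixed locus. By the localization theorem it is bijective after tensoring with $\mathcal K$.

By Corollary \ref{free}, $\mathsf M=H^*_S(\pt)\otimes_{H^*_H(\pt)}A$ is free. Also $H_S^*(\pt)$ is central in $A_S$. So the equation $a\circ\epsilon=\epsilon\circ\iota(a)$ defines an injective homomorphism $\iota\colon A\to A_S\otimes\mathcal K$.

\emph{From $G$ to $C$.} Let $i_C\colon\Gr_C\to\Gr_G$ be the embedding. The algebra $A_S$ is computed on $\Gr_C$ from the complexes $i_C^!\IC_W$ and the natural lax monoidal structure of $i_C^!$. Let $\CT$ be hyperbolic restriction for a generic cocharacter of $S$. Up to a shift on each component, it is the tensor functor of restriction to $C^\vee$, see \cite[\S15]{BR}. There is a natural map $i_C^!\to\CT$. Its cone has torsion $S$-equivariant cohomology, again by the localization theorem.

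This map is compatible with convolution (compare \cite{Mac}). Indeed, the two morphisms
\[
i_C^!\IC_W*i_C^!\IC_{W'}\longrightarrow\CT(\IC_W*\IC_{W'})
\]
that have to be compared extend to $C$-equivariant morphisms of universally locally acyclic complexes on the Beilinson--Drinfeld Grassmannian over $\mathbb A^2$. They agree away from the diagonal, so they agree everywhere.

\emph{The group $C$.} By the geometric Casselman--Shalika formula \cite{FGV}, the Hecke action on the basic Whittaker sheaf of $C$ is a fully faithful functor from $\Rep(C^\vee)$, with no higher Ext groups. Translation by the central element $t^\nu$, for $\nu\in X_*(S)$, is the Hecke operator of a character of $C^\vee$. So, as an algebra, $A_S\otimes\mathcal K$ is the sum over $\nu$ of the spaces of $(C^\vee,\nu)$-semi-invariant functions on $\Gl$, tensored with $\mathcal K$. This is $\Lambda[\Gl/C_0^\vee]\otimes\mathcal K$. The shifts in $\CT$ are linear in $\nu$, so any signs they introduce form a coboundary and can be removed.

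Finally, the component of $A_S(V)\otimes\mathcal K$ indexed by $\epsilon_a$ has dimension one, since $V$ is minuscule. It is spanned by $[t^{\epsilon_a}]$ and corresponds to the line of $v_a$. The last claim now follows from \eqref{wloc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The target of $\iota$ is a commutative domain. Its transcendence degree over $\Lambda$ is $\dim(\Gl/C_0^\vee)+\dim S=D$. The other statements are in Corollary \ref{free}.
\end{proof}

\subsection{Linear algebra}

From now on we are in a row of the table. The algebra $A_\hbar$ is a flat deformation of the commutative algebra $A$. So $A$ has a $\Gl$-invariant Poisson bracket of degree $-2$. By \eqref{moment} we have $\{\mu(y),a\}=y\cdot a$.

\begin{lem}\label{split}
Let $R$ be a commutative domain over $\Lambda$ of transcendence degree at most $n$. Suppose that $\partial_1,\dots,\partial_n$ are commuting locally nilpotent derivations, and that $z_1,\dots,z_n\in R$ satisfy $\partial_iz_j=\delta_{ij}$. Then $R$ is the polynomial ring $\Lambda[z_1,\dots,z_n]$, and $\bigcap_i\ker\partial_i=\Lambda$.
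\end{lem}

\begin{proof}
Put $R'=\bigcap_i\ker\partial_i$. Taylor's formula shows that $R$ is the polynomial ring $R'[z_1,\dots,z_n]$. So $R'$ is a domain algebraic over the algebraically closed field $\Lambda$, and $R'=\Lambda$.
\end{proof}

\subsection{The case $s=3$}

Here $V^*\subset A^1$ and $A^0=\Lambda$. So the bracket restricts to an invariant alternating form on $V^*$.

\begin{prop}\label{nondeg}
This form is nondegenerate.
\end{prop}

\begin{proof}
Since $V$ is irreducible, it suffices to show that the form is nonzero. Let $\xi$ be the generator of $H_S^*(\pt)$, so that $A^{\Gl}=\Lambda[\xi^2]$. By Proposition \ref{loc} and the remark after \eqref{vector}, some homogeneous invariant of positive degree in $\Sym V^*$ has a nonzero image in $A$. This image is a multiple of $r=\xi^{2d}$ for some $d>0$. If the form were zero, the subalgebra generated by $V^*$ would be Poisson commutative, and we would have $\{r,w\}=0$.

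Multiplication by $r$ on the two sides of $A_\hbar(V)$ comes from the two projections of $J_\O\backslash J_F/J_\O$ to $\pt/J_\O$. At the fixed point $t^{\pm\nu}$ they differ by the substitution $\xi\mapsto\xi\pm\hbar$. Write $e_\pm$ for the Euler classes at these two points. Up to an overall sign, \eqref{wloc} gives
\[
[r,w]=\sum_\pm\bigl(r(\xi\pm\hbar)-r(\xi)\bigr)\frac{[t^{\pm\nu}]}{e_\pm},\qquad
\{r,w\}=\sum_\pm\pm r'(\xi)\,\frac{[t^{\pm\nu}]}{e_\pm|_{\hbar=0}} .
\]
The last expression is nonzero, a contradiction.
\end{proof}

The derivations $\{z,\cdot\}$ for $z\in V^*$ have degree $-1$, so they are locally nilpotent by Proposition \ref{deg}. They commute because the brackets on $V^*$ are constants. By (E2) and Theorem \ref{general}, the transcendence degree of $A$ is at most $\dim V$. Proposition \ref{nondeg} and Lemma \ref{split} now give
\[
A=\Sym(V^*)=\Lambda[\Ml].
\]

The element $\mu(y)$ and the quadratic Hamiltonian of $y$ have the same bracket with every function. Their difference is a constant of degree $2$, hence zero. So $\mu$ is the moment map.

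In $A_\hbar$, the commutator of two elements of $V^*$ lies in $\hbar A_\hbar^0=\Lambda\hbar$. So the Rees algebra of the Weyl algebra maps to $A_\hbar$. This map is an isomorphism modulo $\hbar$. Both sides are free over $\Lambda[\hbar]$ and nonnegatively graded, so it is an isomorphism.

\subsection{The case $s=2$}

Here $V^*\subset A^0$. The image of $Q$ lies in $(A^0)^{\Gl}=\Lambda$, and it is nonzero by Proposition \ref{loc} and the remark after \eqref{vector}. By (E4), the subalgebra generated by $V^*$ is
\[
R_0=\Lambda[\Gl/G_X^\vee].
\]
It is Poisson commutative because $A^{-2}=0$.

Let $\mathfrak m\subset R_0$ be the ideal of the base point, and put $R=A/\mathfrak mA$. Then $\Spec A=\Gl\times^{G_X^\vee}\Spec R$. The map $\Gl\times\Spec R\to\Spec A$ is a torsor under the connected group $G_X^\vee$, so $R$ is a domain. Let $n=\dim\Gl/G_X^\vee$. By (E2), the transcendence degree of $R$ is at most $D-n=n$.

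For $b\in R_0$, the derivation $\{b,\cdot\}$ kills $R_0$, so it descends to $R$. These derivations commute. They have degree $-2$, so they are locally nilpotent. Choose a basis $y_1,\dots,y_n$ of a $G_X^\vee$-stable complement to $\g_X^\vee$ in $\g^\vee$. Choose $b_1,\dots,b_n\in R_0$ with $y_j\cdot b_i\equiv-\delta_{ij}$ modulo $\mathfrak m$. Then $\{b_i,\mu(y_j)\}=\delta_{ij}$ in $R$, and Lemma \ref{split} gives
\[
R=\Lambda[\mu(y_1),\dots,\mu(y_n)].
\]
For $y\in\g_X^\vee$, the image of $\mu(y)$ in $R$ is killed by all the $\{b_i,\cdot\}$. So it is a constant of degree $2$, hence zero. Therefore
\[
\Spec A=\Gl\times^{G_X^\vee}(\g_X^\vee)^\perp=T^*(\Gl/G_X^\vee),
\]
and $\mu$ is the moment map.

For the quantization, note that $A_\hbar^0=A^0=R_0$. Multiplication gives a map $R_0\otimes\g^\vee\to A_\hbar^2$. It sends the sections of the stabilizer bundle $\Gl\times^{G_X^\vee}\g_X^\vee$ into $\hbar R_0$. This restriction is $R_0$-linear and equivariant, so it is given by an invariant functional on $\g_X^\vee$. It vanishes because $G_X^\vee$ is semisimple. Together with \eqref{moment}, this shows that the Rees algebra of differential operators on $\Gl/G_X^\vee$ maps to $A_\hbar$. The map is an isomorphism modulo $\hbar$, hence an isomorphism.

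\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\widetilde A=\bigoplus_WR\Hom(\delta,W\star\delta)\otimes W^*$, a dg algebra with a $\Gl$-action. Since $\Rep(\Gl)$ is rigid and semisimple,
\[
R\Hom(W\star\delta,W'\star\delta)=(W^*\otimes W'\otimes\widetilde A)^{\Gl}.
\]
By Proposition \ref{generation}, the objects $W\star\delta$ generate $\cC$. So $\cC\simeq\Perf^{\Gl}(\widetilde A)$ as $\Rep(\Gl)$-module categories, with $\delta$ corresponding to $\widetilde A$. By Corollary \ref{free}, $\widetilde A$ is equivariantly quasi-isomorphic to $A$. The last two subsections identify $A$, the map $\mu$ and the algebra $A_\hbar$.
\end{proof}

\end{document}
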